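\documentclass{amsproc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\X}{\mathfrak X}
\newcommand{\W}{\mathcal W}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Quantum limits on Ramanujan graphs]{Absolute continuity of quantum limits on Ramanujan graphs and hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
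We prove that Ramanujan graphs have no strong scars. For every eigenvector with eigenvalue bounded away from zero, the mass carried by its large values is equidistributed. On a tower of Ramanujan graphs, all quantum limits at nonzero energy are therefore absolutely continuous. No eigenvector is discarded, and we assume no girth condition, randomness or arithmetic structure. The statement fails at energy zero, and it fails for general expanders. The proof classifies the local limits of eigenvectors seen from their large values. It also applies to towers of hyperbolic surfaces with asymptotically optimal spectral gap.
\end{abstract}

\maketitle

\section{Introduction and main results}

Graphs have been used as models of quantum chaos since the work of Kottos and Smilansky \cite{KoS}. One of the basic questions is which geometric properties of a large graph force its eigenvectors to spread out. Anantharaman and Le Masson gave an answer for most eigenvectors.

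\begin{theorem}[\cite{ALM}]\label{t:ALM}
Let $(G_j)$ be $(q+1)$-regular two-sided expanders converging to the regular tree in the Benjamini--Schramm sense. Let $a_j$ be uniformly bounded functions of mean zero on their vertices. Then $\la\psi,a_j\psi\ra=o(1)$ for all but a vanishing proportion of the elements $\psi$ of any orthonormal eigenbasis.
\end{theorem}

This theorem has been reproved \cite{BLML} and extended to non-regular graphs \cite{AS}, to Schreier graphs of other groups \cite{BLS}, and to hyperbolic surfaces \cite{LMS}. Like the Shnirelman theorem, these results leave out an exceptional set of eigenvectors.

On a negatively curved manifold, Rudnick and Sarnak \cite{RS} conjectured that there are no exceptions. A weaker problem is to exclude \emph{strong scars}, by which we mean singular components of the weak limits of the measures $|\psi|^2$. These limits are called quantum limits. They have positive entropy \cite{A}, they have full support on hyperbolic surfaces \cite{DJ}, and they are uniform for Hecke eigenfunctions on compact arithmetic surfaces \cite{Li}. On flat tori they are absolutely continuous, by an argument of Bourgain \cite{Ja}.

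On graphs, individual eigenvectors are well understood in random models \cite{BSz,HY,HHW}, and Nelson proved an equidistribution theorem for Hecke eigenvectors of certain arithmetic covers \cite{Ne}. Without such structure, the main result is that of Brooks and Lindenstrauss \cite{BL}, sharpened in \cite{GS}. It says that on a graph with $n$ vertices and logarithmic girth, a set carrying a fixed fraction of the mass has at least $n^\alpha$ vertices, for a small $\alpha>0$. In the other direction, there are eigenvectors of small support on graphs with second eigenvalue at most $\frac3{\sqrt2}\sqrt q$ \cite{AGS}, and even on Ramanujan graphs at the eigenvalue $0$ \cite{KK}.

In this paper we show that the Ramanujan bound alone excludes strong scars at every nonzero energy.

\bigskip

Fix $q\ge2$. Let $G_j$ be finite connected $(q+1)$-regular graphs, with vertex sets $V_j$ of cardinality $n_j$. Loops and multiple edges are allowed. We write $A$ for the adjacency operator, without normalization, and take norms with respect to counting measure. Our only assumption on the graphs is the following.

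\medskip
\noindent(RAM) For every $\eta>0$ there is $L$ such that, for all large $j$ and all $h:V_j\to\R$,
\[
\la h,Ah\ra\le(2\sqrt q+\eta)\|h\|_2^2+\frac L{n_j}\|h\|_1^2 .
\]

\begin{example}
If the second largest eigenvalue of $G_j$ is at most $2\sqrt q+o(1)$, then (RAM) holds with $L=q+1$. This covers all Ramanujan graphs, bipartite or not, and typical random regular graphs \cite{Fr}.
\end{example}

\begin{example}\label{ex:tower}
Let $G_0\leftarrow G_1\leftarrow\cdots$ be a tower of coverings. The \emph{new} eigenvalues of $G_j$ are those of $A$ on the functions with zero sum on each fibre of $G_j\to G_{j-1}$. We call the tower \emph{asymptotically Ramanujan} if they are at most $2\sqrt q+o(1)$. Then (RAM) holds with $L=(q+1)n_l$, where $l$ is a level beyond which all new eigenvalues are at most $2\sqrt q+\eta$. Congruence towers as in \cite{LPS} are examples, and by \cite{MSS} every connected regular simple graph is the base of such a tower.
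\end{example}

The inverse limit $V_\infty$ of the vertex sets of a tower is a compact space with a uniform probability measure $\mathrm m$. A unit vector $\psi_j$ on $V_j$ defines the probability measure $\mu_j=n_j|\psi_j|^2\,\mathrm m$ on $V_\infty$. We say that $(\psi_j)$ is a \emph{quasimode of energy $\lambda\in\R$} if
\[
\|\psi_j\|_2=1,\qquad \|(A-\lambda)\psi_j\|_2\longrightarrow0 .
\]
No rate is required. Normalized eigenvectors whose eigenvalues tend to $\lambda$ are the main example.

\begin{theorem}\label{t:ac}
On an asymptotically Ramanujan tower, let $(\psi_j)$ be a quasimode of energy $\lambda\ne0$. Then every weak limit point of $(\mu_j)$ is absolutely continuous with respect to $\mathrm m$.
\end{theorem}

We deduce this from an equidistribution theorem that needs no tower. A directed edge $e$ has an origin $o(e)$, a terminus $t(e)$ and a reverse $\bar e$. Write $e\to e'$ if $o(e')=t(e)$ and $e'\ne\bar e$, and let $BF(e)=\sum_{e\to e'}F(e')$ be the non-backtracking operator. For a function $a$ on the vertices, put
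\[
\delta_k(a)=\sup_e\big|q^{-k}B^k(a\circ t)(e)\big| .
\]
This is the largest average of $a$ after $k$ steps of a non-backtracking walk.

\begin{theorem}\label{t:main}
Assume \textup{(RAM)}, and let $(\psi_j)$ be a quasimode of energy $\lambda\neq0$. Let $a_j:V_j\to[-1,1]$ satisfy
\begin{equation}\label{e:mix}
\lim_{k\to\infty}\limsup_{j\to\infty}\delta_k(a_j)=0 .
\end{equation}
Then, for every sequence $K_j\to\infty$,
\[
\sum_{x\in V_j}a_j(x)\Big(|\psi_j(x)|^2-\frac{K_j}{n_j}\Big)_+\longrightarrow0 .
\]
\end{theorem}

Condition \eqref{e:mix} holds for a function lifted from a fixed graph and orthogonal to the eigenspaces $\pm(q+1)$; see \S\ref{s:concl}. Thus only the values of size $O(n_j^{-1/2})$ can prevent equidistribution on a fixed base. In particular, localization implies quantum unique ergodicity.

\begin{corollary}
In Theorem \ref{t:main}, suppose that $\|\psi_j\|_1=o(\sqrt{n_j})$, as happens when $\psi_j$ has $1-o(1)$ of its mass on $o(n_j)$ vertices. Then $\la\psi_j,a_j\psi_j\ra\to0$.
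\end{corollary}

Indeed, $\sum_x\min(|\psi_j(x)|^2,K_j/n_j)\le\sqrt{K_j/n_j}\,\|\psi_j\|_1$, which tends to $0$ if $K_j$ grows slowly enough.

\begin{remark}\label{r:bundle}
We prove both theorems for sections of arbitrary flat unitary bundles over $G_j$, of any rank, with $|\psi_j(x)|$ the norm in the fibre. Functions on a finite cover of $G_j$ are such sections. So Theorem \ref{t:ac} also applies to the projected mass of eigenvectors of arbitrary covers of the $G_j$, which need not be expanders.
\end{remark}

\begin{remark}
We do not prove that quantum limits are uniform. That is false in this generality, since a non-uniform eigenvector of $G_0$ lifts to every level. Section \ref{s:sharp} shows that atoms can occur at $\lambda=0$, and at $\lambda=-1$ on towers of expanders. The proofs use compactness and give no rate.
\end{remark}

The method extends to surfaces. Call a tower $S_0\leftarrow S_1\leftarrow\cdots$ of closed connected oriented hyperbolic surfaces asymptotically Ramanujan if its new Laplace eigenvalues are at least $\frac14-o(1)$. Such towers exist over every $S_0$ \cite{MPvH}, and Selberg's conjecture predicts that congruence towers are examples. Let $\mathrm m$ be the normalized area measure on the inverse limit $S_\infty$.

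\begin{theorem}\label{t:surf}
Let $(S_j)$ be an asymptotically Ramanujan tower. Let $\psi_j$ be $L^2$-normalized real Laplace eigenfunctions on $S_j$, with eigenvalues tending to $\lambda\in(\frac14,\infty)$, and put $\rho_j=\operatorname{area}(S_j)\,\psi_j^2$. For every $K_j\to\infty$, each weak limit point of $(\rho_j-K_j)_+\mathrm m$ is a multiple of $\mathrm m$. Each weak limit point of $\rho_j\mathrm m$ is absolutely continuous with respect to $\mathrm m$.
\end{theorem}

It is observed in \cite{ALM} that a notion of limit for the pairs $(G_j,|\psi_j|^2)$ was lacking. The limits of \cite{BSz,ABL} choose the root uniformly, and so lose the mass carried by large values. We choose the root according to that mass and classify the resulting limits (Theorem \ref{t:rigid}).

Several ingredients are borrowed. The invariance property of our limits is a weighted mass transport principle \cite{AlL}, of the kind satisfied by tail processes in extreme value theory \cite{BaS}. The passage from $A$ to $B$ is that of \cite[\S7]{ALM}. Applying the Ramanujan bound to positive functions on small sets goes back to Kahale \cite{Ka}. The classification is close in spirit to the uniqueness of boundary realizations studied by Kuhn and Steger \cite{KuS}.

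\section{Theorems \ref{t:ac} and \ref{t:main}: outline of the proof}\label{s:outline}

Here we derive the two theorems from Proposition \ref{p:limit} and Theorem \ref{t:rigid}, which are proved in the next two sections. Let $\X$ be the $(q+1)$-regular tree, with root $o$.

\subsection{Passing to the tree}
Put $\theta_j=(|\psi_j|^2-K_j/n_j)_+$. If Theorem \ref{t:main} fails, then along a subsequence
\begin{equation}\label{e:fail}
\Big|\sum_x a_j(x)\theta_j(x)\Big|\ge c>0 .
\end{equation}
Proposition \ref{p:limit} then provides a random eigenfunction $\psi$ on $\X$, with values in a Hilbert space, and random functions $a,\theta$ such that
\begin{equation}\label{e:faillim}
\E[a(o)\theta(o)]\ne0,\qquad \delta_k(a)\le\epsilon_k:=\limsup_j\delta_k(a_j).
\end{equation}
Moreover $0\le\theta\le|\psi|^2$, $\theta(o)\le 1$, and $\theta(x)=\theta(y)$ whenever $|\psi(x)|=|\psi(y)|$.

\subsection{Horospheres and equidistribution}
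By Theorem \ref{t:rigid}, either $\psi\equiv0$, or $\psi$ determines an end $\xi$ of $\X$ and is constant on the horospheres about $\xi$. Call the neighbour of $x$ towards $\xi$ its parent. Let $\mathcal D_k(x)$ be the set of the $q^k$ descendants of $x$ in generation $k$, taken to be empty if $\psi\equiv0$.

The function $\theta$ is constant on $\mathcal D_k(x)$, and the average of $a$ on this set has modulus at most $\epsilon_k$. Two applications of the mass transport identity \eqref{e:mtp} give
\[
\big|\E[a(o)\theta(o)]\big|=\Big|\E\sum_{y\in\mathcal D_k(o)}a(y)\theta(y)\Big|
\le\epsilon_k\,\E\sum_{y\in\mathcal D_k(o)}\theta(y)=\epsilon_k\,\E\theta(o).
\]
Since $\epsilon_k\to0$, this contradicts \eqref{e:faillim} and proves Theorem \ref{t:main}.

\subsection{Conclusion}\label{s:concl}
In the setting of Theorem \ref{t:ac}, put $\rho_j=n_j|\psi_j|^2$ and suppose that $\rho_j\mathrm m\to\mu$ along a subsequence. After a diagonal extraction, $\min(\rho_j,K)$ converges weak-$*$ in $L^\infty(\mathrm m)$ to some $f_K$, for each integer $K$. The $f_K$ increase to a function $f\in L^1(\mathrm m)$. If $K_j\to\infty$ slowly enough, then $\min(\rho_j,K_j)\mathrm m\to f\mathrm m$, and hence
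\[
(\rho_j-K_j)_+\,\mathrm m\longrightarrow\nu:=\mu-f\mathrm m .
\]

Let $a$ be a real eigenvector of a fixed $G_l$, with eigenvalue $|\lambda'|<q+1$. We have
\[
B(a\circ t)=\lambda'\,a\circ t-a\circ o,\qquad B(a\circ o)=q\,a\circ t .
\]
The roots of $z^2-\lambda'z+q$ have modulus less than $q$, so $\delta_k(a)\to0$. Lifting $a$ to $G_j$ does not change $\delta_k(a)$. By Theorem \ref{t:main}, $\int a\,d\nu=0$.

These functions, together with the constants and, if some $G_l$ is bipartite, the sign of the bipartition, span a dense subspace of $C(V_\infty)$. So $\nu$ is a multiple of $\mathrm m$, or in the bipartite case a multiple of $\mathrm m$ on each side. Therefore $\mu=f\mathrm m+\nu$ is absolutely continuous.

\section{Elements of local convergence at large values}\label{s:limit}

\subsection{Configurations}
We regard all Hilbert spaces as real.

\begin{definition}
A \emph{configuration} $\omega=(Q,m,\theta,a)$ on $\X$ consists of
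\begin{itemize}
\item a positive semidefinite kernel $Q(x,y)=\la\psi(x),\psi(y)\ra$, where the Hilbert-valued function $\psi$ is determined up to isometry;
\item a weight $m>0$ with $|\psi|^2\le m$ and $m(x)\le2q\,m(y)$ for neighbours $x,y$;
\item a function $0\le\theta\le|\psi|^2$ with $|\theta(x)-\theta(y)|\le\big||\psi(x)|^2-|\psi(y)|^2\big|$ for all $x,y$;
\item a function $a:\X\to[-1,1]$.
\end{itemize}
\end{definition}

The set $\W$ of configurations with $m(o)=1$ is compact and metrizable for pointwise convergence. For $r>0$ put $r\omega=(rQ,rm,r\theta,a)$. A Borel function of $\omega$ has \emph{degree} $\beta$ if it is multiplied by $r^\beta$ when $\omega$ is replaced by $r\omega$. For instance, $|\psi(x)|$ has degree $\frac12$.

An automorphism $\gamma$ of $\X$ acts by pull-back. A function $h(\omega;x)$ is \emph{covariant} if $h(\gamma^*\omega;x)=h(\omega;\gamma x)$, and similarly for functions of edges or paths. We usually omit $\omega$.

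A probability measure $\Prob$ on $\W$ is \emph{balanced} if
\begin{equation}\label{e:bal}
\E\,\Phi(\gamma^*\omega)=\E\,\Phi(\omega)
\end{equation}
for all $\gamma\in\Aut(\X)$ and all $\Phi\ge0$ of degree $1$. Since $m>0$, a scale-invariant event of probability zero then has all its translates of probability zero.

The group $\Aut(\X)$ is transitive on non-backtracking paths of a given length. So the expectation of a covariant function of degree $1$ of such a path does not depend on the path. In particular,
\begin{equation}\label{e:mtp}
\E\sum_y\Theta(o,y)=\E\sum_y\Theta(y,o)
\end{equation}
for $\Theta$ covariant of degree $1$, provided it is nonnegative or $\E\sum_y|\Theta(o,y)|<\infty$.

Let $\mathcal V$ be the Hilbert space of real covariant functions $h$ of a vertex, of degree $\frac12$, with $\|h\|^2=\E h(o)^2<\infty$. By \eqref{e:bal}, $A$ is a bounded self-adjoint operator on $\mathcal V$. We call $\Prob$ \emph{Ramanujan} if the norm of this operator is at most $2\sqrt q$.

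\subsection{Construction of the limit}

\begin{proposition}\label{p:limit}
Assume \textup{(RAM)}. Let $(\psi_j)$ be a quasimode of energy $\lambda$, let $K_j\to\infty$, and suppose that \eqref{e:fail} holds. Then there is a balanced Ramanujan measure $\Prob$ for which $A\psi=\lambda\psi$ almost surely and \eqref{e:faillim} holds.
\end{proposition}

\begin{proof}
Let $dp$ be the uniform probability measure on covering maps $p:\X\to G_j$. Its restriction to any finite subtree is uniform among locally injective maps, so it is $\Aut(\X)$-invariant. For $v=p(o)$ put
\[
m_j(v)=\sum_{y\in\X}(2q)^{-d(o,y)}|\psi_j(p(y))|^2 .
\]
This depends only on $v$, and $\sum_vm_j(v)=C_0$ depends only on $q$. A flat bundle becomes trivial on $\X$, so pulling back $\psi_j,m_j,\theta_j,a_j$ by $p$ gives a configuration $\omega_p$.

Introduce the slowly varying cut-off
\[
w_j=\min\Big\{1,\Big(\frac{n_jm_j}{K_j}\Big)^{\eta_j}\Big\},\qquad\eta_j=(\log K_j)^{-1/2},
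\]
and let $Z_j=\sum_vw_j(v)m_j(v)$. Since $w_j=1$ wherever $\theta_j>0$, we have $c\le Z_j\le C_0$. The ratio of the values of $w_j$ at neighbouring vertices tends uniformly to $1$. Splitting according to whether $m_j\le\sqrt{K_j}/n_j$ or not, we find
\begin{equation}\label{e:L1}
\frac1{\sqrt{n_j}}\sum_v\sqrt{w_j(v)m_j(v)}\le\sqrt{C_0}\,K_j^{-\eta_j/4}+C_0K_j^{-1/4}\longrightarrow0 .
\end{equation}

Define a probability measure $\Prob_j$ on $\W$ by
\[
\E_j\Phi=\frac{n_j}{Z_j}\int w_j(p(o))\,\Phi(\omega_p)\,dp\qquad(\Phi\text{ of degree }1),
\]
and let $\Prob$ be a weak limit point. If $\Phi$ is continuous, the invariance of $dp$ and the slow variation of $w_j$ give \eqref{e:bal} in the limit. Both sides of \eqref{e:bal} are integrals of $\Phi|_{\W}$ against finite measures, so it extends to Borel $\Phi$.

Next, $\E_j|(A-\lambda)\psi(o)|^2\le\|(A-\lambda)\psi_j\|_2^2/c\to0$, which gives the eigenvalue equation. Also $|\E_j[a(o)\theta(o)]|\ge c/C_0$, and an upper bound on $\delta_k(a)$ is a closed condition. This gives \eqref{e:faillim}.

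Finally, let $h\in\mathcal V$ be nonnegative with $h(\cdot\,;o)$ continuous on $\W$. Then $h_j(p(o))=h(\omega_p;o)$ defines a function on $V_j$ with $h_j\le C\sqrt{m_j}$. Apply (RAM) to $\sqrt{w_j}\,h_j$ and divide by $Z_j$. The last term of (RAM) vanishes in the limit by \eqref{e:L1}, and we get
\[
\E[h(o)Ah(o)]\le2\sqrt q\;\E h(o)^2 .
\]
Elements of $\mathcal V$ correspond to functions in $L^2(\W,\Prob)$ invariant under the compact stabilizer of $o$, so the continuous ones are dense. Since $|\la h,Ah\ra|\le\la|h|,A|h|\ra$, the measure $\Prob$ is Ramanujan.
\end{proof}

\section{Classification of the limits}\label{s:rigid}

\begin{theorem}\label{t:rigid}
Let $\Prob$ be a balanced Ramanujan measure with $A\psi=\lambda\psi$ almost surely. Then almost surely one of the following holds.
\begin{enumerate}
\item[(a)] $\psi\equiv0$.
\item[(b)] There is an end $\xi$, covariant and of degree $0$, such that $\psi$ is constant on each horosphere about $\xi$.
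\item[(c)] $\lambda=0$, and each neighbour of the support of $\psi$ lies outside the support and is adjacent to exactly two points of it, where $\psi$ takes opposite values.
\end{enumerate}
\end{theorem}

The idea is to study the total variation of the boundary distribution of $\psi$. The Ramanujan bound allows it to be infinite near at most one end. If there is such an end, mass transport gives (b). If there is none, any cancellation in the boundary distribution would produce infinite mass.

We assume $|\lambda|<2\sqrt q$ until \S\ref{s:edge}. All statements hold almost surely.

\subsection{Variation and cancellation}
Let $\zeta$ be a root of $q\zeta^2-\lambda\zeta+1=0$. It is not real, and $|\zeta|=q^{-1/2}$. In the complexified Hilbert space, put
\[
f(e)=\psi(t(e))-\zeta\,\psi(o(e)).
\]
The eigenvalue equation gives $Bf=\zeta^{-1}f$. Set
\[
F=|f|,\qquad U=q^{-1/2}B,\qquad D=UF-F .
\]
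The functions $F$ and $D$ are covariant of degree $\frac12$, and are bounded by $C\sqrt{m(o(e))}$. By the triangle inequality, $D\ge0$. Moreover $D(e)=0$ exactly when the vectors $f(e')$, $e\to e'$, are nonnegative multiples of one vector. The sequence $U^kF$ increases to
\begin{equation}\label{e:u}
u=F+\sum_{k\ge0}U^kD\in[0,\infty],\qquad\text{and}\qquad Uu=u .
\end{equation}

\begin{lemma}\label{l:key}
We have $\E[D(\bar e)u(e)]<\infty$. In particular, $u(e)=\infty$ implies $D(\bar e)=0$.
\end{lemma}

\begin{proof}
For covariant functions of an edge, of degree $\frac12$, write $[F_1,F_2]=\E[F_1(\bar e)F_2(e)]$. Then $[F_1,UF_2]=[UF_1,F_2]$. Indeed, both sides equal $\sqrt q\,\E[F_1(e_1)F_2(e_2)]$, where $e_1,e_2$ are distinct edges with the same origin.

Let $A_k$ be summation over the sphere of radius $k$. For $k\ge1$ it is a polynomial in $A$, whose value at $2\sqrt q\cos\vartheta$ is
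\[
q^{k/2}\Big(\frac{q-1}q\,\frac{\sin(k+1)\vartheta}{\sin\vartheta}+\frac2q\cos k\vartheta\Big).
\]
As $\Prob$ is Ramanujan, $\|A_k\|\le(k+1)q^{k/2}$ on $\mathcal V$.

Put $h(x)=\sum_{o(e)=x}F(e)$. Then $F(\bar e)\le h(t(e))$ and $B^kF(e)\le A_{k-1}h(t(e))$. Hence
\[
M_k:=[F,U^kF]\le k\|h\|^2\qquad(k\ge1).
\]
On the other hand, $M_{k+1}-M_k=[D,U^kF]$ is nondecreasing in $k$. These differences are therefore at most $\|h\|^2$, and monotone convergence proves the lemma.
\end{proof}

\subsection{Infinite variation}
Consider the invariant event that $u(e)=\infty$ for some $e$. Since $Uu=u$, an edge where $u$ is infinite has a successor where it is infinite, and $u$ is infinite on all its predecessors. So there is an end $\xi$ such that $u=\infty$ on every edge pointing towards $\xi$.

By Lemma \ref{l:key}, $D=0$ on every edge pointing away from $\xi$. By \eqref{e:u}, $u=F<\infty$ on those edges. Thus $\xi$ is unique, and it is covariant of degree $0$.

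Let $e_x$ be the edge from the parent of $x$ to $x$. By Cauchy--Schwarz,
\begin{equation}\label{e:CS}
|f(e_x)|^2=\frac1q\Big|\sum_{y\in\mathcal D_1(x)}f(e_y)\Big|^2\le\sum_{y\in\mathcal D_1(x)}|f(e_y)|^2 .
\end{equation}
By \eqref{e:mtp}, the two sides have the same finite expectation on our event. So equality holds, and the vectors $f(e_y)$ in \eqref{e:CS} coincide. Hence $\psi$ takes a single value on the children of $x$.

By the eigenvalue equation, this value is determined by the values of $\psi$ at $x$ and at its parent. By induction $\psi$ is constant on each $\mathcal D_k(x)$. Any two points of a horosphere lie in a common $\mathcal D_k(x)$, so (b) holds.

\subsection{Finite variation}
We now work on the complementary event, where $u$ is finite everywhere.

\begin{lemma}\label{l:finite}
On this event, $F(e)>0$ implies $D(\bar e)=0$.
\end{lemma}

\begin{proof}
Write $\check u(e)=u(\bar e)$. If $e\to e'$, the successors of $\bar e'$ are $\bar e$ and the successors of $e$ other than $e'$. Summing the identity $u(\bar e')=Uu(\bar e')$ over $e'$ gives $U\check u=\check u+(q-1)q^{-1/2}u$. Therefore
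\begin{equation}\label{e:linear}
U^k\check u=\check u+k\,\frac{q-1}{\sqrt q}\,u .
\end{equation}

To a path $e_0\to\cdots\to e_k$ assign the weight
\[
q^{-k/2}D(\bar e_0)\,\frac{F(e_k)^2}{u(\bar e_k)} ,
\]
taken to be $0$ if $D(\bar e_0)=0$ or if we are outside our event. The denominator is positive when $D(\bar e_0)>0$, by \eqref{e:u}. The weight is covariant of degree $1$.

Again by \eqref{e:u}, the total weight of all paths ending at a given edge $e$ is at most $F(e)^2$. For each $k$, as many paths start at $e$ as end at $e$. So the total weight of the paths starting at $e$ has finite expectation.

Suppose that $D(\bar e)>0$. By Cauchy--Schwarz and \eqref{e:linear}, the paths with $k$ steps starting at $e$ have total weight
\[
D(\bar e)\,U^k\Big(\frac{F^2}{\check u}\Big)(e)
\ge D(\bar e)\frac{(U^kF(e))^2}{U^k\check u(e)}
\ge\frac{D(\bar e)F(e)^2}{u(\bar e)+k\sqrt q\,u(e)} .
\]
The sum over $k$ diverges unless $F(e)=0$.
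\end{proof}

Let $\psi(x)\ne0$. The vectors $f(e)$ with $o(e)=x$ all have the same nonzero imaginary part $-(\operatorname{Im}\zeta)\psi(x)$. By Lemma \ref{l:finite}, any $q$ of them are positive multiples of one another, and so they are equal. As $q\ge2$, all $q+1$ are equal. Thus
\begin{equation}\label{e:star}
\psi(y)=\frac{\lambda}{q+1}\psi(x)\qquad\text{for every neighbour $y$ of $x$.}
\end{equation}

If $\lambda\ne0$, then $\psi(y)\neq0$, and \eqref{e:star} at $y$ gives $\lambda^2=(q+1)^2$. This is impossible, so (a) holds.

If $\lambda=0$, then $\psi(y)=0$. The vectors $f(e)$ with $o(e)=y$ are then the values of $\psi$ at the neighbours of $y$, and their sum is zero. If three or more were nonzero, Lemma \ref{l:finite} would make any two nonzero ones positive multiples of each other, and the sum could not vanish. So exactly two are nonzero, and (c) holds.

\subsection{The remaining energies}\label{s:edge}
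Let $|\lambda|\ge2\sqrt q$ and $h=|\psi|$. We have $Ah\ge|\lambda|h\geq0$, while $\|Ah\|\le2\sqrt q\,\|h\|$ in $\mathcal V$. So $h=0$ if $|\lambda|>2\sqrt q$.

If $|\lambda|=2\sqrt q$, then $Ah=2\sqrt q\,h$. Put $P(e)=h(t(e))-q^{-1/2}h(o(e))$. Then
\[
UP=P,\qquad U^k(h\circ t)=h\circ t+kP .
\]
Since $h\geq0$, this forces $P\ge0$. Moreover
\[
\E[P(e)P(\bar e)]=\Big(1+\frac1q\Big)\frac{2\sqrt q}{q+1}\|h\|^2-\frac2{\sqrt q}\|h\|^2=0 .
\]

If $\psi\not\equiv0$, then $h>0$ everywhere and $P(e)+P(\bar e)>0$. So $P$ is positive on exactly one orientation of each edge. As $UP=P$, these oriented edges all point to one end $\xi$, and $h$ is multiplied by $q^{-1/2}$ at each step away from $\xi$. Equality in $Ah\ge|\lambda|h$ shows that $\psi/h$ is multiplied by the sign of $\lambda$ along each edge. Hence (b) holds, and Theorem \ref{t:rigid} is proved.

\section{Necessity of the hypotheses}\label{s:sharp}

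Case (c) of Theorem \ref{t:rigid} is the pattern of the eigenvectors of Kamber and Kaufman \cite{KK}. It also produces singular quantum limits.

\begin{proposition}
For every $q\ge2$ there is an asymptotically Ramanujan tower with an atomic quantum limit at energy $0$. There is also a tower with a uniform spectral gap and an atomic quantum limit at energy $-1$. In both towers $n_j\to\infty$.
\end{proposition}

\begin{proof}
Let $H$ be a connected subgraph of a connected $(q+1)$-regular graph $G$. Let $Y$ be the regular graph obtained by attaching trees to $H$, and let $\varrho\ge2\sqrt q$ bound its spectral radius. We claim that for each $\epsilon>0$, $G$ has arbitrarily large covers that contain a lifted copy of $H$ and have all new eigenvalues at most $\varrho+\epsilon$.

Take a random $N$-sheeted cover, defined by independent uniform permutations $\sigma_e$, one for each edge. By \cite{BC}, its new eigenvalues are at most $2\sqrt q+o(1)$ with probability tending to $1$. Add a sheet $*$, fixed by $\sigma_e$ for $e\in H$. For $e\notin H$, insert it as $x_e\mapsto*\mapsto\sigma_e(x_e)$, where the sheets $x_e$ are independent and uniform. This affects a bounded set $W$ of vertices. Around each of them the new cover converges locally, in probability, to $Y$ or to $\X$.

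Fix realizations with these properties, and suppose they have new unit eigenvectors with eigenvalues above $\varrho+\epsilon$. If their mass on $W$ does not tend to $0$, a pointwise limit is a nonzero $\ell^2$ eigenfunction on $Y$ or $\X$ with eigenvalue above $\varrho$, which is impossible. Otherwise, setting them to zero on $W$ changes their norms, fibre sums and Rayleigh quotients by $o(1)$. This contradicts the bound for the unmodified cover, and proves the claim.

Suppose $\varrho<q+1$. Iterating with $\epsilon\to0$ gives a tower of connected graphs with compatible copies of $H$. We make two choices.

First take $H=K_{2,q+1}\subset K_{q+1,q+1}$, and let $v,v'$ be its two vertices of degree $q+1$. Consider the function on $Y$ equal to $(q+1)/(2\sqrt q)$ at $v,v'$ and to $q^{-d(\cdot,H)/2}$ elsewhere. It is a positive eigenfunction with eigenvalue $2\sqrt q$, so Schur's test allows $\varrho=2\sqrt q$. At every level, $\mathbf 1_v-\mathbf 1_{v'}$ is an eigenvector with eigenvalue $0$.

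Next let $H\subset K_{q+2}$ consist of all edges meeting one of two given vertices $v,v'$. The essential spectral radius of $Y$ is $2\sqrt q$, and $\pm(q+1)$ are not $\ell^2$ eigenvalues, so we may take $\varrho<q+1$. Now $\mathbf 1_v-\mathbf 1_{v'}$ has eigenvalue $-1$.

In both cases the quantum limit consists of two atoms.
\end{proof}

\section{Proof of Theorem \ref{t:surf}}

The second assertion follows from the first as in \S\ref{s:concl}. For the first, fix a continuous function $a$ of mean zero on some $S_l$, and put $\theta_j=(\psi_j^2-K_j/n_j)_+$, where now $n_j=\operatorname{area}(S_j)$. We assume that $|\int_{S_j}a\theta_j|\ge c>0$ along a subsequence and derive a contradiction. Let $\HH$ be the upper half-plane and $\mathsf G=\mathrm{PSL}_2(\R)$.

\subsection{The limit}
Lift $\psi_j$ to $\HH$ and put
\[
m_j(z)=C\int_\HH e^{-2d(z,z')}\psi_j(z')^2\,dz' .
\]
The function $\log m_j$ is $2$-Lipschitz, and $\int_{S_j}m_j$ does not depend on $j$. By elliptic estimates, we can choose $C$ so that $\psi_j^2\le m_j$, and every derivative of $\psi_j$ is $O(\sqrt{m_j})$. Hence the $\mathsf G$-translates of $(\psi_j,m_j,\theta_j,a)$, scaled to have $m(i)=1$, are relatively compact for locally uniform convergence.

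Repeat the construction of Proposition \ref{p:limit}, with the same cut-off $w_j$ and with $dp$ the normalized Haar measure on the unit tangent bundle of $S_j$. We obtain a random configuration $(\psi,m,\theta,a)$ on $\HH$ that satisfies \eqref{e:bal} for $\gamma\in\mathsf G$. Here $\psi$ is real, $\Delta\psi=-\lambda\psi$, the function $a$ is a translate of the original one, and $\E[a(i)\theta(i)]\ne0$. As before, $\theta$ takes equal values where $\psi^2$ does.

The spectral hypothesis gives
\begin{equation}\label{e:HC}
\E\sqrt{m(z)m(z')}\le C(1+r)e^{-r/2},\qquad r=d(z,z').
\end{equation}
To see this, let $\phi_{\lambda'}$ be the spherical function of eigenvalue $\lambda'$, and fix $\eta>0$. The eigenfunctions of the tower with eigenvalue below $\frac14-\eta$ span a finite-dimensional space, coming from a fixed level. By \eqref{e:L1}, the projection of $\sqrt{w_jm_j}$ on this space tends to $0$. On its orthogonal complement, averaging over circles of radius $r$ has norm at most $\phi_{1/4-\eta}(r)$. Let $j\to\infty$ and then $\eta\to0$, and use $\phi_{1/4}(r)\le C(1+r)e^{-r/2}$.

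\subsection{The boundary distribution}
Write $\lambda=\frac14+s^2$ with $s>0$, and put $\sigma=\frac12+is$. By Helgason's theorem \cite[Introduction, \S4]{He}, the Poisson transform is a bijection from distributions on $\partial\HH$ onto eigenfunctions of at most exponential growth. Let $T$ be the distribution corresponding to $\psi$, and let $T_g$ be its expression in the chart $g\in\mathsf G$. Thus
\begin{equation}\label{e:poisson}
\psi(g(x+iy))=\int\Big(\frac y{(x-t)^2+y^2}\Big)^{\sigma}T_g(dt),\qquad T_{g\gamma}=|\gamma'|^{-\sigma}\gamma^*T_g .
\end{equation}
The pairing is over the whole circle $\R\cup\{\infty\}$, and $\gamma^*T_g(\chi)=T_g(\chi\circ\gamma^{-1})$. Apply the closed graph theorem on the Banach space of eigenfunctions that are $O(e^{d(i,\cdot)})$. It gives constants $C,N$ such that
\begin{equation}\label{e:order}
|T_g(\chi)|\le C\|\chi\|_{C^N}\sqrt{m(gi)}\qquad\text{if }\operatorname{supp}\chi\subset[-2,2].
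\end{equation}

If $\psi\not\equiv0$, then $T$ has full support. Otherwise we could choose $g$ so that $T_g$ has compact support in $\R$. For large $x$, as $y\to0$,
\[
y^{-1/2}\psi(g(x+iy))=y^{is}\int(x-t)^{-2\sigma}T_g(dt)+o(1).
\]
The left side is real and $s\neq0$, so the integral vanishes. Expanding in powers of $1/x$ shows that all moments of $T_g$ vanish, so $T=0$.

We use the following elements of $\mathsf G$:
\[
n_b(z)=z+b,\qquad\alpha(z)=z/2,\qquad\iota(z)=-1/z .
\]
Let $b_0,b_1,\dots$ be independent and uniform on $[-\frac12,\frac12]$. Let $\nu_k$ be the law of $\sum_{l<k}2^{-l}b_l$, and let $\varphi$ be the density of the infinite sum. The function $\varphi$ is smooth and even, and is positive exactly on $(-1,1)$. With $\varphi_k=2^k\varphi(2^k\cdot)$, we have $\varphi=\nu_k*\varphi_k$. The densities of $\nu_k$ converge uniformly to $\varphi$.

In analogy with Section \ref{s:rigid}, put
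\[
F(g)=|T_g(\varphi)|,\qquad UF(g)=\sqrt2\int F(gn_b\alpha)\,d\nu_1(b),\qquad D=UF-F .
\]
By \eqref{e:poisson},
\begin{equation}\label{e:moll}
2^{k/2}F(gn_b\alpha^k)=|T_g*\varphi_k(b)|,\qquad U^kF(g)=\int|T_g*\varphi_k|\,d\nu_k .
\end{equation}
In particular $D\ge0$. By \eqref{e:order}, $F(g)\le C\sqrt{m(gi)}$, and
\[
|F(g\gamma)-F(g)|\le C\,d(\gamma,1)\sqrt{m(gi)}
\]
for $\gamma$ near $1$. So $D$ is continuous.

Fix a countable dense set $\mathsf G_0\subset\mathsf G$. For $g_0\in\mathsf G_0$ write $g^b=g_0n_b\iota$, so that $g^b\infty=g_0b$.

\begin{lemma}\label{l:one}
Almost surely, there is at most one point of $\partial\HH$ near which $T$ is not a measure.
\end{lemma}

\begin{proof}
Put $M_k=2^{k/2}\E[F(g)F(g\iota\alpha^k)]$. This does not depend on $g$, and $0\le M_k\le C(k+1)$ by \eqref{e:HC}. We have the identity
\[
(n_b\alpha)^{-1}\iota\alpha^k=\iota\alpha^{k+1}\,(\iota\, n_{-2^{-k}b}\,\iota),
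\]
whose last factor is within $O(2^{-k})$ of $1$ when $|b|\le\frac12$. Using \eqref{e:bal}, the Lipschitz bound for $F$, and \eqref{e:HC}, we obtain
\[
2^{k/2}\E[D(g)F(g\iota\alpha^k)]=M_{k+1}-M_k+O((k+1)2^{-k}).
\]
The right side is bounded along a subsequence of $k$.

Take $g=g^b$ and integrate over a bounded interval $I$. By \eqref{e:moll} and Fatou's lemma, almost surely, for all $g_0\in\mathsf G_0$ and all $I$,
\[
\liminf_k\int_ID(g^b)\,|T_{g_0}*\varphi_k(b)|\,db<\infty .
\]
So $T$ is a measure near $g^b\infty$ whenever $D(g^b)>0$. Every $g\in\mathsf G$ can be approximated by elements $g^b$ with $g^b\infty=g\infty$. Hence $T$ is a measure near $g\infty$ whenever $D(g)>0$.

Suppose $T$ is not a measure near $\xi$. Then $D(g)=0$ for all $g$ with $g\infty=\xi$. This set of $g$ is stable under right multiplication by $n_b\alpha$, so $U^kF=F$ on it. By \eqref{e:moll}, $T_g$ is a measure on $(-1,1)$ for all such $g$. Thus $T$ is a measure near every point other than $\xi$.
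\end{proof}

\begin{lemma}\label{l:none}
Almost surely, if $T$ is a measure on $\partial\HH$, then $\psi\equiv0$.
\end{lemma}

\begin{proof}
We restrict all expectations to the invariant event that $T$ is a nonzero measure. Let $h>0$ be the Poisson transform of $|T|$ with exponent $\frac12$ in place of $\sigma$. By \eqref{e:poisson} it does not depend on the chart. It is covariant of degree $\frac12$, and $\log h$ is $\frac12$-Lipschitz. By \eqref{e:moll},
\[
\sum_kU^kD(g)\le\int\varphi\,d|T_g|\le Ch(gi).
\]
Multiply by $(m/h)(gi)$ and take expectations. The values of $m/h$ at $gi$ and $gn_bi$ are comparable for $|b|\le1$, so \eqref{e:bal} gives
\[
\sum_k2^{k/2}\,\E\Big[D(g)\,\frac mh(g\alpha^{-k}i)\Big]\le C\qquad(g\in\mathsf G).
\]
Take $g=g^b$, for which $g\alpha^{-k}i=z_{b,k}:=g_0(b+i2^{-k})$. Almost surely, for all $g_0\in\mathsf G_0$ and all bounded intervals $I$,
\begin{equation}\label{e:sum}
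\sum_k\int_ID(g^b)\,2^{k/2}\frac mh(z_{b,k})\,db<\infty .
\end{equation}

Let $I$ have positive length. The Poisson formula for $h$ gives $\int_I2^{k/2}h(z_{b,k})\,db=O(k)$. Since $T$ has full support, \eqref{e:moll} gives
\[
\liminf_k\int_I2^{k/2}\sqrt{m(z_{b,k})}\,db\ge C^{-1}\liminf_k\int_I|T_{g_0}*\varphi_k|>0 .
\]
By Cauchy--Schwarz, $\int_I2^{k/2}(m/h)(z_{b,k})\,db\ge c'/k$ for large $k$, with a random $c'>0$. So \eqref{e:sum} prevents $D(g^b)$ from having a positive lower bound on any interval. By continuity, $D\equiv0$.

Now $U^kF=F$, and letting $k\to\infty$ in \eqref{e:moll} gives $|T_g(\varphi)|\geq\int\varphi\,d|T_g|$. Thus $T_g$ has constant phase on $(-1,1)$, for every $g$. Compare $g$ with $g\gamma$, where $\gamma$ is close to $1$ and not affine. By \eqref{e:poisson} and full support, $|\gamma'|^{-is}$ must be constant near $0$. This is false, so our event has probability zero.
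\end{proof}

\subsection{Conclusion}
We restrict to the event $\psi\not\equiv0$, since $\theta=0$ otherwise. By Lemmas \ref{l:one} and \ref{l:none}, there is a unique point $\xi$ near which $T$ is not a measure. It is covariant of degree $0$. In a chart where $\xi=\infty$, put $X=y\partial_y$ and $Y=y\partial_x$. These vector fields do not depend on the choice of such a chart.

Let $\tau$ be a covariant diffeomorphism of $\HH$ of degree $0$, with constant Jacobian $J$. Let $\Phi=O(m)$ be covariant of degree $1$. Then
\begin{equation}\label{e:jac}
\E\Phi(i)=J\,\E\Phi(\tau i).
\end{equation}
Indeed, the function $\Theta(z,z')=\Phi(\tau z)\mathbf 1_{d(\tau z,z')\le1}$ satisfies $\E\Theta(i,z)=\E\Theta(z,i)$ by \eqref{e:bal}, and integrating in $z$ gives \eqref{e:jac}.

The flows of $Y$ and $X$ at time $t$ have Jacobians $1$ and $e^{-t}$. Differentiating \eqref{e:jac} shows that $Y$ and $Z=X-\frac12$ are skew-symmetric on $\psi$ and its derivatives, for the inner product $\la f_1,f_2\ra=\E[f_1(i)f_2(i)]$. Since $\Delta=Z^2+Y^2-\frac14$ and $[Z,Y]=Y$, we get the Rellich-type identity
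\[
0=\la[Z,\Delta]\psi,\psi\ra=2\la Y^2\psi,\psi\ra=-2\|Y\psi\|^2 .
\]
So $\psi$, and hence $\theta$, is constant on the horocycles about $\xi$. Applying \eqref{e:jac} to the flow $\tau_t$ of $Y$, we find
\[
\E[a(i)\theta(i)]=\E\Big[\theta(i)\,\frac1R\int_0^Ra(\tau_ti)\,dt\Big].
\]
The horocycle flow of $S_l$ is uniquely ergodic \cite{Fu}, so the inner average tends to $0$ uniformly as $R\to\infty$. This contradicts $\E[a(i)\theta(i)]\ne0$ and proves Theorem \ref{t:surf}.

\end{document}
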